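\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}

\title{Curve classes on unirational varieties \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective rationally connected variety of dimension $n$ over an algebraically closed field $k$, and let $l$ be a prime invertible in $k$. We fix an isomorphism $\Z_l(1)\cong\Z_l$, write $H_i(X)=H^{2n-i}_{et}(X,\Z_l)$, and set
\begin{equation}
Z^{2n-2}(X)_l={\rm Coker}\,\big(cl:CH_1(X)\otimes\Z_l\rightarrow H_2(X)\big).
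\end{equation}
This group is finite. It vanishes exactly when the integral Tate conjecture holds at $l$ for $1$-cycles on $X$. For $k=\mathbb{C}$ it is the $l$-primary part of the defect of the integral Hodge conjecture.

Voisin asked whether this birational invariant can be nonzero, and in particular whether it can be nonzero for a unirational variety, where it would give a new obstruction in the L\"uroth problem (see \cite{voisin}). Over $\mathbb{C}$ she proved the integral Hodge conjecture for all uniruled threefolds \cite{voisinuniruled}. In \cite{voisin} she showed that the group is constant in families of rationally connected complex varieties, and that it is preserved by reduction modulo a prime $p\neq l$ at which the fiber is smooth and separably rationally connected. With Schoen's theorem \cite{schoen}, this gave its vanishing over $\mathbb{C}$ under the Tate conjecture. Unconditional proofs were found recently by Hu and Wu \cite{huwu} and by Tian and Xu \cite{tianxu}. The latter obtain the following in any characteristic.

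\begin{theo}\label{theotianxu} (Tian--Xu \cite[Theorems 1.6, 1.7, 1.9]{tianxu}) Assume that $X$ is separably rationally connected. Then:

(i) $Z^{2n-2}(X)_l=0$.

(ii) The cycle class map to $H_2(X)$ is injective on the $l$-primary torsion of the group $B_1(X)$ of $1$-cycles modulo algebraic equivalence.

(iii) Every class in $H_3(X)$ is supported on a surface.
\end{theo}

The proof uses very free curves, so it leaves out the rationally connected varieties of characteristic $p$ which have none. There were reasons to expect that the conclusion does not depend on separability. Universal homeomorphisms change neither $l$-adic cohomology nor Chow groups with $p$ inverted. Statement (i) holds for all unirational surfaces. Above all, Schoen's theorem has no separability hypothesis: if the Tate conjecture holds for divisors on surfaces over finite fields, then (i) holds for every smooth projective rationally connected variety over $\overline{\F}_p$.

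We show in this note that all three statements are false for unirational varieties. The first result answers Voisin's question in positive characteristic, in the smallest possible dimension.

\begin{theo}\label{theomain} Let $k$ be an algebraically closed field of characteristic $p>0$, other than $\overline{\F}_p$. Let $n\geq3$, with $n=3$ if $p=2$. Let $q$ be a power of $p$ and let $m>1$ be a divisor of $q+1$ whose prime factors are all greater than $n$. Then there is a smooth projective, simply connected, unirational variety $X$ of dimension $n$ over $k$ such that
$$Z^{2n-2}(X)_l\cong\Z_l/m\Z_l\quad\text{for every prime }l\nmid 2p.$$
More precisely, there is a morphism $X\rightarrow\PP^1$ such that every curve in $X$ has degree divisible by $m$ over $\PP^1$, while $H_2(X)$ contains a class of degree $1$. If $n\geq4$, then $H_2(X)$ is torsion free.
\end{theo}

One can take for $m$ any power of any prime $l>n$ modulo which $p$ has even order, and there are infinitely many such primes. So in every positive characteristic the group $Z^4$ of unirational threefolds is unbounded, and the theorem of \cite{voisinuniruled} on uniruled threefolds fails. By \cite{ctk}, these threefolds have $H^3_{nr}(X,\Q_l/\Z_l)\neq0$ for $l\mid m$. For $n\geq4$, the curve classes prove that $X$ is irrational although its fundamental group and its Artin--Mumford invariant at $l$ are trivial.

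The invariance under deformation and specialization fails as well.

\begin{theo}\label{theojump} Let $p$ be odd, and let $n$, $m$ be as above. There is a smooth projective family $\mathcal{X}\rightarrow B$ of unirational $n$-folds over a smooth connected curve over $\overline{\F}_p$ such that, for $l\mid m$, the group $Z^{2n-2}(\,\cdot\,)_l$ is $\Z_l/m\Z_l$ on the geometric generic fiber and is zero on some closed fiber.
\end{theo}

Our next result concerns parts (ii) and (iii) of Theorem \ref{theotianxu}.

\begin{theo}\label{theogriff} Let $k$ be algebraically closed of odd characteristic $p$, of transcendence degree at least $2$ over $\F_p$. Let $l\geq5$ be a prime modulo which $p$ has even order.

1) There is a smooth projective unirational sevenfold over $k$ carrying a $1$-cycle which is homologically trivial, and whose class modulo algebraic equivalence is nonzero and killed by a power of $l$.

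2) There is a smooth projective unirational sevenfold $X$ over $k$ and a class in $H_3(X)$ which is not supported on any surface.
\end{theo}

Finally, Koll\'ar \cite{kollarportug} asked whether rational curves suffice to generate the curve classes. Tian and Zong \cite{tianzong} proved that they generate $CH_1(X)$ when $X$ is separably rationally connected. Here the hypothesis is needed already over $\overline{\F}_p$.

\begin{prop}\label{proprat} Let $l\geq5$ be a prime modulo which $p$ has even order. There is a smooth projective unirational fourfold $X$ over $\overline{\F}_p$ containing a curve whose class in $H_2(X)$ is not a $\Z_l$-combination of classes of rational curves.
\end{prop}

The examples start from Shioda's discovery that the Fermat surface of degree $q+1$ is unirational and that such surfaces can have free quotients \cite{shioda74}, \cite{shioda77}. We twist a Fermat hypersurface by an isogeny of elliptic curves, and then divide by an involution to make the base rational. The cycles are controlled by degenerating the elliptic curve. This method goes back to Gabber (see \cite{ctelliptic}), and it was used for the integral Hodge conjecture by Benoist and Ottem \cite{benoistottem}. The closest complex analogue of Theorem \ref{theomain} is the pencil of Enriques surfaces of Ottem and Suzuki \cite{ottemsuzuki}, which has trivial $CH_0$ but is not uniruled. A cyclic isogeny can degenerate to a Kummer cover or to a cover of dual graphs. The passage from one degeneration to the other drives the proof of Theorem \ref{theotianxu}(i); here each of them provides an obstruction.

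The construction has limits. It says nothing about primes $l$ modulo which $p$ has odd order, nor about Fano varieties, and we do not claim that dimension $7$ is optimal in Theorem \ref{theogriff}.

\section{Twisted Fermat hypersurfaces}\label{sectwist}

Put $N=q+1$ and let $F\subset\PP^n$, $n\geq3$, be the smooth hypersurface
$$x_0^N+\cdots+x_n^N=0.$$
It is acted on by the diagonal group $T_N=\mu_N^{n+1}/\mu_N$ and by the involution $\iota$ which exchanges $x_i$ and $x_{n-i}$. Choose $\epsilon\in\F_{q^2}$ with $\epsilon^N=-1$. The line $\Lambda$ spanned by
$$v=(1,\epsilon,0,\ldots,0),\qquad w=(0,\ldots,0,\epsilon,1)$$
lies on $F$ and is stable under $\iota$.

The following lemma is a twisted form of the unirationality of $F$ (cf. \cite{shioda74}, \cite{shiodakatsura}). The parametrization by tangent lines is known, see for example \cite{cheng}.

\begin{lemm}\label{leunirat} Let $K\supset k$ be a field, and let $F'$ be the twist of $F_K$ by $\iota$ and a quadratic \'etale $K$-algebra. Then $F'$ contains a $K$-line and is unirational over $K$.
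\end{lemm}
{\bf Proof.} As $\iota$ acts linearly on $k^{n+1}$ and on $\langle v,w\rangle$, Hilbert's Theorem 90 shows that $F'$ is a hypersurface in $\PP^n_K$ containing a line $\Lambda'\cong\PP^1_K$. Set $\beta(x,y)=\sum x_i^qy_i$. The tangent hyperplane to $F$ at $x$ is $\beta(x,\cdot)=0$. If $y$ lies in it, the equation of $F$ restricts on the line $\{\lambda x+\mu y\}$ to
$$\mu^q\big(\lambda\beta(y,x)+\mu\beta(y,y)\big).$$
Hence a tangent line at $x$ which is not contained in $F$ meets $F$ in $qx$ and one residual point. This defines over $K$ a rational map
$$\PP(T_{F'}|_{\Lambda'})\dashrightarrow F'$$
from a $K$-rational variety. We check over $\overline{K}$ that it is defined somewhere and dominant.

Let $y\in F$ be general and put $h=\beta(v,y)/\beta(w,y)$, a nonconstant function of $y$. The point $x=v+cw$ with $c^q=-h$ satisfies $\beta(x,y)=0$. Since $v$ and $w$ are defined over $\F_{q^2}$, we have $\beta(y,x)=\beta(w,y)^q(h^q+c)$, which vanishes only if $h^{q^2}=h$. So $\beta(y,x)\neq0$, and $y$ is the residual point of the tangent line $\langle x,y\rangle$.
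\cqfd

The variety $F$ is simply connected, so $H_1(F)=0$. Moreover $H_2(F)$ is generated by curve classes. For $n\geq4$ it is $\Z_l[\Lambda]$, by the Lefschetz theorem. For $n=3$ it is $NS(F)\otimes\Z_l$, because a unirational surface has Picard number $b_2$ \cite{shioda74} and the cokernel of the cycle map for divisors is torsion free.

Let now $E$ be an elliptic curve over $k$ and $A\subset E$ a finite subgroup of order prime to $2p$. Let $\rho:A\rightarrow T_N$ be a homomorphism such that
\begin{equation}\label{eqanti}
\iota\rho(a)\iota=\rho(-a)\quad\text{for all }a\in A.
\end{equation}
The group $A$ acts freely on $F\times E$ by $(x,e)\mapsto(\rho(a)x,e+a)$. The quotient
$$X'=(F\times E)/A\longrightarrow E'=E/A$$
is a smooth projective $n$-fold, fibered with fiber $F$. By (\ref{eqanti}), the involution $(\iota,-1)$ descends to $X'$. We denote it again by $\iota$.

If $p$ is odd, its fixed locus is smooth. We let $b:\widetilde{X}\rightarrow X'$ be the blow-up of this locus and $\pi:\widetilde{X}\rightarrow X$ the quotient by $\iota$; then $X$ is smooth and projective. If $p=2$ and $n=3$, we let $X$ be a projective resolution of $X'/\iota$ which is an isomorphism over the smooth locus \cite{cossartpiltant}. We then resolve the map $X'\dashrightarrow X$ by a sequence $b:\widetilde{X}\rightarrow X'$ of blow-ups with smooth centers \cite{cutkosky}, and again get a morphism $\pi:\widetilde{X}\rightarrow X$ of degree $2$. In both cases $X$ maps to $E'/\!\pm1\cong\PP^1$.

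\begin{lemm}\label{leX} The variety $X$ is unirational and simply connected.
\end{lemm}
{\bf Proof.} It is dominated by $(F\times E)/\iota$. The generic fiber of the latter over $E/\!\pm1\cong\PP^1$ is a twist as in Lemma \ref{leunirat}, so $X$ is unirational.

The generic fiber $V$ of $X\rightarrow\PP^1$ is the twist of $F$ by the Galois cover $E\rightarrow E'/\!\pm1$, whose group is $A\rtimes\langle\iota\rangle$. The stabilizer of a point of $E$ meets $A$ trivially. As $|A|$ is odd, it is trivial or conjugate to $\langle\iota\rangle$. By Lemma \ref{leunirat}, $V$ therefore has a point over every completion of $k(\PP^1)$. Since $F$ is simply connected, a connected \'etale cover of $X$ is induced over $V$ by a separable extension of $k(\PP^1)$. The local points extend to formal sections of $X$, so this extension is everywhere unramified, hence trivial.
\cqfd

We call {\it degree} of a class in $H_2(X')$ or $H_2(X)$ its intersection number with a fiber over $E'$ or $\PP^1$ respectively.

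\begin{lemm}\label{lecoh} Let $l\nmid2p$.

1) The inclusion of a fiber and the degree give an exact sequence
\begin{equation}\label{eqleray}
0\rightarrow H_2(F)_A\rightarrow H_2(X')\stackrel{\deg}{\longrightarrow}\Z_l\rightarrow0,
\end{equation}
where the subscript denotes coinvariants.

2) The map $b_*\pi^*$ preserves degrees, and the map $\pi_*b^*$ multiplies them by $2$.

3) If $\delta$ is the gcd of the degrees of curves in $X'$, then $Z^{2n-2}(X)_l\cong\Z_l/\delta\Z_l$.

4) If $n\geq4$, then $H_2(X)$ is torsion free.
\end{lemm}
{\bf Proof.} 1) In the Leray spectral sequence of $X'\rightarrow E'$, the sheaf $R^{2n-3}$ vanishes because $H_1(F)=0$. So $H^{2n-2}(X',\Z_l)$ is an extension of $H^0(E',R^{2n-2})=\Z_l$ by $H^2(E',R^{2n-4})=H_2(F)_A$.

2) If $f$ and $f'$ are the classes of the fibers of $X$ and $X'$, then $\pi^*f=2b^*f'$. Apply the projection formula and $\pi_*\pi^*=2$.

3) Since $H_2(F)$ is algebraic, (\ref{eqleray}) shows that the degree identifies $H_2(X')$ modulo curve classes with $\Z_l/\delta\Z_l$. By the blow-up formula, $H_2(\widetilde{X})$ is the direct sum of $b^*H_2(X')$ and of a free module generated by $1$-cycles. Hence $b_*$ is an isomorphism modulo curve classes. As $\pi_*\pi^*=2$, the map $b_*\pi^*$ embeds $Z^{2n-2}(X)_l$ into $\Z_l/\delta\Z_l$. It is onto by 2).

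4) Here $H_2(F)_A=\Z_l$. So $H_2(\widetilde{X})$ is torsion free, and $\pi^*$ embeds $H_2(X)$ in it.
\cqfd

\section{Degrees of curves and failure of deformation invariance}

Let $k_0\subset k$ be a countable algebraically closed subfield and $j\in k$ transcendental over $k_0$. Let $k_1\subset k$ be the algebraic closure of $k_0(j)$, and $E$ the elliptic curve over $k_1$ with invariant $j$. Let $\Omega$ be an algebraic closure of $k_0((s))$. We fix a $k_0$-embedding $k_1\subset\Omega$ sending $j$ to the invariant of the Tate curve $\mathbb{G}_m/s^{\Z}$, and an isomorphism of $E_\Omega$ with that curve. We then say that $E$ is {\it of Tate type over $k_0$}. Its torsion points are identified with those of $\Omega^*/s^{\Z}$.

Since $\Omega$ has infinite transcendence degree over $k_1$, any finitely generated extension of $k_1$ embeds into it. Consequently, a cycle, a subvariety or an equivalence between cycles which exists over $k$, on a variety defined over $k_1$, may be assumed to be defined over a finite extension $K$ of $k_0((s))$. Let $v_K$ be the normalized valuation of $K$. The minimal regular model $\mathcal{E}$ of $E_K$ has as special fiber a polygon with $v_K(s)$ sides. A root of unity $\zeta$ of order prime to $p$ acts on the identity component $\mathbb{G}_m$ of this polygon by $u\mapsto\zeta u$. A point $s^{1/m}\in K^*$ rotates the polygon by $v_K(s)/m$ sides.

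Let $m$ be as in Theorem \ref{theomain}, and define
\begin{equation}\label{eqrho}
\rho:\mu_m\rightarrow T_N,\qquad\rho(\zeta)={\rm diag}(1,\zeta,\ldots,\zeta^n).
\end{equation}
This satisfies (\ref{eqanti}). If $\zeta\neq1$, its order exceeds $n$, so the eigenvalues of $\rho(\zeta)$ are distinct. Its fixed points in $\PP^n$ are then the coordinate points, which are not on $F$. Thus {\it $\mu_m$ acts freely on $F$}.

\begin{prop}\label{propdiv} Let $E$ be of Tate type over $\overline{\F}_p$. Assume that $A$ contains $\mu_m\subset E$ and that $\rho|_{\mu_m}$ is given by (\ref{eqrho}). Then every curve in $X'$ or in $X$ has degree divisible by $m$.
\end{prop}
{\bf Proof.} By Lemma \ref{lecoh}, 2), it is enough to treat $X'$. A curve of degree $d$ in $X'$ pulls back to a $\mu_m$-invariant cycle on $F\times E$ of degree $d$ over $E$. We may assume that it is defined over a field $K$ as above. Its generic fiber is a $0$-cycle $z$ of degree $d$ on $F_{K(E)}$, invariant under the action of $\mu_m$ on both $F$ and $K(E)$.

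As $F$ is proper and defined over $\overline{\F}_p$, a $0$-cycle on $F$ over the fraction field of a discrete valuation ring containing $\overline{\F}_p$ specializes to a $0$-cycle over the residue field: one intersects its closure with the special fiber. This operation is defined on cycles, preserves the degree and commutes with automorphisms.

Specialize $z$ first at the generic point of the identity component of the special fiber of $\mathcal{E}$. We get an invariant $0$-cycle on $F$ over $\overline{\F}_p(u)$, where $\zeta$ acts by $u\mapsto\zeta u$. Specialize next at $u=0$. The group acts trivially on the new residue field $\overline{\F}_p$. So we have a $0$-cycle of degree $d$ on $F_{\overline{\F}_p}$ which is invariant under $\rho(\mu_m)$. All orbits have $m$ elements, hence $m$ divides $d$.
\cqfd

{\bf Proof of Theorem \ref{theomain}.} Take $E$ of Tate type over $\overline{\F}_p$, $A=\mu_m$ and $\rho$ as in (\ref{eqrho}). By Lemma \ref{leX}, $X$ is unirational and simply connected. The image of $\{x\}\times E$ in $X'$ has degree $m$, so $\delta=m$ by Proposition \ref{propdiv}. The remaining assertions follow from Lemma \ref{lecoh}.
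\cqfd

\begin{rema}{\rm The proof shows that the generic fiber of $X\rightarrow\PP^1$ is a form of the Fermat hypersurface over $k(t)$ which has points in all completions and has index $m$. For $n=3$, Theorem \ref{theotianxu} shows in addition that every dominant rational map from a smooth projective separably rationally connected threefold to $X$ has degree divisible by $m$. Indeed, after resolving the map, one sees that its degree annihilates $Z^4(X)_l$.}
\end{rema}

The next two proofs use the plane section $C=F\cap\{x_3=\cdots=x_n=0\}$ and its free quotient $D=C/\mu_m$. The curve $C$ has genus $q(q-1)/2$ and $q^3+1$ points over $\F_{q^2}$, so all its Frobenius eigenvalues equal $-q$. By Tate's theorem \cite{tate}, the Jacobians of $C$ and $D$ are isogenous over $\overline{\F}_p$ to powers of a supersingular elliptic curve. For two abelian varieties $J_1$, $J_2$ of this kind, the same theorem gives
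\begin{equation}\label{eqtate}
{\rm Hom}(J_1,J_2)\otimes\Z_l={\rm Hom}_{\Z_l}(T_lJ_1,T_lJ_2).
\end{equation}
We identify $\mu_m$ with $\Z/m$ and denote by $\tau\in H^1(D,\Z/m)$ the class of the cover $C\rightarrow D$. It has order $m$, as $C$ is connected.

\medskip

{\bf Proof of Theorem \ref{theojump}.} Let $B$ be the connected component of the modular curve $Y_1(m)$ over $\overline{\F}_p$ which contains the pair $(E,\mu_m)$ used above, with its chosen generator. Since $m\geq5$, it carries a universal curve. We perform the construction of Section \ref{sectwist} over $B$. As $p$ is odd, the fixed locus of $\iota$ is smooth over $B$, and the blow-up and the quotient commute with base change. We get a smooth projective family of unirational varieties, whose geometric generic fiber is the variety of Theorem \ref{theomain}.

The curve $B$ maps onto the $j$-line, so it has a point at which the elliptic curve $E_0$ is supersingular. Let $\eta\in H^1(E_0',\Z/m)$ be the class of the cover $E_0\rightarrow E_0'$. By Poincar\'e duality there are $\eta'\in H^1(E'_0,\Z/m)$ and $\tau'\in H^1(D,\Z/m)$ with $\eta\cup\eta'=1$ and $\tau\cup\tau'=1$. By (\ref{eqtate}), there is a morphism $\phi:D\rightarrow E_0'$ such that $\phi^*\eta=\tau$ and $\phi^*\eta'=\tau'$. Its degree is congruent to $1$ modulo $m$.

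The equality $\phi^*\eta=\tau$ says that $\phi$ lifts to an equivariant map $C\rightarrow E_0$. Its graph in $F\times E_0$ descends to a curve of degree $\deg\phi$ in $(F\times E_0)/\mu_m$. So $\delta=1$ on this fiber, and Lemma \ref{lecoh} concludes the proof.
\cqfd

{\bf Proof of Proposition \ref{proprat}.} Take $n=3$ and $m=l$. The surface $S=F/\mu_l$ is smooth and unirational. Let $X=S\times S$, and let $\alpha\in H^2(X,\Z/l)$ be the exterior square of the class of the cover $F\rightarrow S$. Being a product of classes of degree $1$, it vanishes on every rational curve. Its restriction to $D\times D$ is $\tau\otimes\tau\neq0$. By (\ref{eqtate}), $H_2(D\times D)$ is generated by curves, so $\alpha$ is nonzero on one of them.
\cqfd

\section{Griffiths group and coniveau}

In this section $p$ is odd, $n=3$, $l\geq5$ divides $N=q+1$, and $m$ is the largest power of $l$ dividing $N$. Let $T\cong(\Z/m)^3$ be the $l$-primary part of $T_N$. Conjugation by $\iota$ splits it as $T^+\times T^-$. Here $T^+$ is cyclic of order $m$, with generator $g$, and $T^-\cong(\Z/m)^2$ contains $\rho(\mu_m)$.

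Let $E$ be of Tate type over $\overline{\F}_p$. We extend (\ref{eqrho}) to an isomorphism $\rho:E[m]\cong T^-$ and apply the construction of Section \ref{sectwist} with $A=E[m]$. We denote the resulting threefolds by $W'$ and $W$ instead of $X'$ and $X$. The automorphism $(g,{\rm id})$ of $F\times E$ commutes with $A$ and $\iota$, so it acts on $W'$ and $W$, preserving degrees.

These data are defined over a countable algebraically closed subfield $k_0\subset k$ of transcendence degree $1$. We choose a second elliptic curve $E_2$, of Tate type over $k_0$, and let $Q=s^{1/m}\in E_2$, a point of order $m$.

We need one computation in equivariant \'etale cohomology. For diagonal cubic surfaces, a related computation was made by Uematsu \cite{uematsu}.

\begin{lemm}\label{lesymbol} Let $\eta_1,\eta_2,\eta_3$ be a basis of ${\rm Hom}(T_N,\F_l)$. Then $\eta_1\cup\eta_2\cup\eta_3=0$ in $H^3([F/T_N],\F_l)$.
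\end{lemm}
{\bf Proof.} The coarse space of $[F/T_N]$ is the plane $P=\{\sum y_i=0\}\subset\PP^3$, where $y_i=x_i^N$. Let $L_i=\{y_i=0\}\subset P$. The stabilizer over a point lying on exactly $r$ of these four lines is $\mu_N^r$, with $r\leq2$. We use the Leray spectral sequence of $[F/T_N]\rightarrow P$. The stalks of the direct images $R^j$ of $\F_l$ are the groups $H^j(\mu_N^r,\F_l)$.

We have $R^1=\bigoplus_i\F_{l,L_i}$. The Bockstein map of $0\rightarrow\Z/l\rightarrow\Z/lm\rightarrow\Z/m\rightarrow0$ gives an injection $\bigoplus_i\F_{l,L_i}\rightarrow R^2$ whose cokernel has finite support. Hence $H^1(P,R^2)=0$. Also $H^3(P,R^0)=0$. Our class vanishes in every stalk of $R^3$, because $r\leq2$ and $l$ is odd. It therefore lies in a subquotient of
$$H^2(P,R^1)=\bigoplus_{i=0}^3H^2(L_i,\F_l).$$

The group $\mathfrak{S}_4$ acts on the whole situation by permuting coordinates. It acts on $\eta_1\cup\eta_2\cup\eta_3$ by the sign, and on $H^2(P,R^1)$ by the permutation representation. As $l\geq5$, the sign is not a constituent of the permutation representation, so the class is zero.
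\cqfd

\begin{prop}\label{propW} The unirational threefold $W$ has the following properties.

(a) Every curve in $W$ has degree divisible by $l$.

(b) Every $g$-invariant class in $H_2(W)$ has degree divisible by $l$.

(c) There are a class $\gamma\in H_2(W)$ of degree prime to $l$ and a $1$-cycle $z$ on $W$ such that $cl(z)=(g-1)\gamma$, and $l^cz\in(g-1)B_1(W)$ for some $c\geq0$.
\end{prop}
{\bf Proof.} Part (a) is Proposition \ref{propdiv}. The maps $b_*\pi^*$ and $\pi_*b^*$ commute with $g$, so by Lemma \ref{lecoh} it suffices to prove (b) and (c) for $W'$.

(b) Let $g$ act on $E_2$ by translation by $Q$, and consider the fibration
$$Y'=(W'\times E_2)/\langle g\rangle=(F\times E\times E_2)/T\longrightarrow E_2'=E_2/\langle Q\rangle,$$
with fiber $W'$. Choose $\eta_1,\eta_2$ trivial on $T^+$ and $\eta_3$ trivial on $T^-$. As $Y'$ maps to $[F/T_N]$, Lemma \ref{lesymbol} gives $\eta_1\cup\eta_2\cup\eta_3=0$ on $Y'$.

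The classes $\eta_1,\eta_2$ come from a basis of $H^1(E/E[m],\F_l)$. So $\eta_1\cup\eta_2$ restricts on $W'$ to a nonzero multiple of the fiber class $f'$. The class $\eta_3$ comes from a nonzero class on $E_2'$. Let $R^2$ be the local system on $E_2'$ with stalk $H^2(W',\F_l)$. The Leray term $H^1(E_2',R^2)$ is not affected by any differential, so $\eta_3\otimes f'=0$ in it.

A $g$-invariant class in $H_2(W')$ of degree $d$ defines a morphism $R^2\rightarrow\F_l$, which sends $\eta_3\otimes f'$ to $d\eta_3$. Hence $l$ divides $d$.

(c) Choose $\gamma\in H_2(W')$ of degree $1$. By (\ref{eqleray}), $(g-1)\gamma$ lies in $H_2(F)_A$. The push-forward $e$ of the class of $\{x\}\times E$ has degree $m^2$. It does not depend on $x$, so it is $g$-invariant. Thus
$$m^2(g-1)\gamma=(g-1)(m^2\gamma-e)\in(g-1)H_2(F)_A.$$
So the image of $(g-1)\gamma$ in $H_2(F)_T=NS(F)_T\otimes\Z_l$ is torsion. It is therefore the image of a divisor $z$ on $F$ whose class in $NS(F)_T$ is killed by a power $l^c$.

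We view $z$ as a cycle in a fiber of $W'$. After adding to $\gamma$ an element of $H_2(F)_A$, we have $cl(z)=(g-1)\gamma$. Since $E$ is connected, the map $NS(F)\rightarrow B_1(W')$ factors through $NS(F)_A$, and so $l^cz\in(g-1)B_1(W')$.
\cqfd

\begin{lemm}\label{lenonalg} Let $Y=(W\times E_2)/\langle g\rangle$, where $g$ translates $E_2$ by $Q$. The image of $z\times\{0\}$ in $Y$ is not algebraically equivalent to zero.
\end{lemm}
{\bf Proof.} Let $H\subset H_2(W)$ be the submodule of classes of degree divisible by $l$, and let $M=H/(g-1)H$. This is a finitely generated $\Z_l$-module. By (a), every $1$-cycle on $W$ has a class in $M$. The class of $z$ is nonzero. Indeed, if $(g-1)\gamma=(g-1)\gamma'$ with $\gamma'\in H$, then $\gamma-\gamma'$ contradicts (b). Choose $r$ such that the class of $z$ is not in $l^rM$.

Algebraically trivial cycles form a divisible subgroup of the Chow group over an algebraically closed field. If the lemma were false, our cycle would thus be divisible by $l^r$ in $CH_1(Y_K)$, for a finite extension $K$ of $k_0((s))$. We may assume that $s^{1/m}\in K$ and $v_K(s)\geq3m$.

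The translation by $Q$ acts freely on the model $\mathcal{E}_2$ of $E_2$. Let $Y_0$ be the special fiber of $(W\times\mathcal{E}_2)/\langle g\rangle$. Each component of $Y_0$ is the isomorphic image of the product of $W$ with a side of the polygon. So every integral subvariety of $Y_0$ lifts to the special fiber of $W\times\mathcal{E}_2$, and the lift is unique up to a power of $g$.

Lifting a curve and pushing it forward to $W$ defines a homomorphism from the $1$-cycles of $Y_0$ to $M$. It kills rational equivalence, because integral surfaces lift too. Composing with the specialization map \cite[\S20.3]{fulton}, we get a homomorphism $CH_1(Y_K)\rightarrow M$ which sends our cycle to the class of $z$. This contradicts the choice of $r$.
\cqfd

{\bf Proof of Theorem \ref{theogriff}, 1).} Consider the automorphisms
$$\tilde g(w_1,w_2,e)=(gw_1,g^{-1}w_2,e+Q),\qquad\sigma(w_1,w_2,e)=(w_2,w_1,-e)$$
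of $W\times W\times E_2$. The first generates a free action, and $\sigma\tilde g\sigma=\tilde g^{-1}$. Let $X'=(W\times W\times E_2)/\langle\tilde g\rangle$. Let $b:\widetilde{X}\rightarrow X'$ be the blow-up of the fixed locus of $\sigma$, and $\pi:\widetilde{X}\rightarrow X$ the quotient by $\sigma$. Then $X$ is a smooth projective sevenfold. Since $W$ is unirational, $X$ is dominated by $(\mathbb{A}^3\times\mathbb{A}^3\times E_2)/\sigma$. This is birational to a vector bundle over $E_2/\!\pm1\cong\PP^1$, so $X$ is unirational.

Let $i:W\rightarrow X'$ be induced by $w\mapsto(w,w_0,0)$, for some $w_0\in W$. As $W\times E_2$ is connected, $i\circ g$ and $i$ belong to a connected family of morphisms. Hence $i_*(g-1)=0$, both on $H_2(W)$ and on $B_1(W)$. By (c), the cycle
$$\xi=\pi_*b^*i_*z$$
has zero class in $H_2(X)$ and is killed by $l^c$ in $B_1(X)$. The second property shows that its $l'$-adic class also vanishes for $l'\neq l,p$.

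On the other hand, $b_*\pi^*\xi=i_*z+\sigma_*i_*z$. The morphism $X'\rightarrow Y$ which forgets $w_2$ contracts $\sigma_*i_*z$, and sends $i_*z$ to the cycle of Lemma \ref{lenonalg}. So $\xi$ is not algebraically equivalent to zero.
\cqfd

For the second part, let $f\in H^2(W,\F_l)$ be the fiber class. By (a), it vanishes on every closed subset of dimension at most $1$. Let $\eta\in H^1(E_2,\F_l)$ be the class of the cover $\mathbb{G}_m/s^{l\Z}\rightarrow\mathbb{G}_m/s^{\Z}$.

\begin{lemm}\label{lesurf} The class $f\otimes\eta\in H^3(W\times E_2,\F_l)$ vanishes on every closed subset $\Sigma$ of dimension at most $2$.
\end{lemm}
{\bf Proof.} We may assume that $\Sigma$ is of pure dimension $2$ and defined over a finite extension $K$ of $k_0((s))$. Let $L$ be the pull-back of an ample line bundle on $W$, and enlarge $K$ so that $v_K(s)>L^2\cdot\Sigma$. Let $\mathcal{S}$ be the closure of $\Sigma$ in $W\times\mathcal{E}_2$, and $\Sigma_0$ its special fiber.

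We have $L^2\cdot\Sigma_0=L^2\cdot\Sigma$ by flatness. Every component of $\Sigma_0$ contributes a nonnegative integer to this number, and a component lying over a node of the polygon contributes at least $1$. So there is a node $\nu$ whose fiber $\Sigma_\nu\subset\Sigma_0$ has dimension at most $1$.

The class $\eta$ extends to $\mathcal{E}_2$, and on the polygon it is the class of a cover of the dual graph. If $\theta$ is the partial normalization of the polygon at $\nu$, this is, up to a unit, the class of the extension
$$0\rightarrow\F_l\rightarrow\theta_*\F_l\rightarrow\F_{l,\nu}\rightarrow0.$$
Pulling this sequence back to $\Sigma_0$, we see that $(f\otimes\eta)|_{\Sigma_0}$ is, up to a unit, the coboundary of $f|_{\Sigma_\nu}$. It is therefore zero. By proper base change, $f\otimes\eta$ vanishes on $\mathcal{S}$, hence on $\Sigma$.
\cqfd

{\bf Proof of Theorem \ref{theogriff}, 2).} This time let $X'=W\times W\times E_2$, and define $b$, $\pi$ and $X$ from the involution $\sigma$ as before. Again $X$ is a smooth projective unirational sevenfold. Let $f_1,f_2$ be the two pull-backs of $f$ to $X'$. The class $\omega'=(f_1-f_2)\cup\eta$ is $\sigma$-invariant, so $b^*\omega'=\pi^*\omega$ for some $\omega\in H^3(X,\F_l)$.

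By Lemma \ref{lesurf}, $b^*\omega'$ vanishes on every closed subset of dimension at most $2$ of $\widetilde{X}$. The same is then true of $\omega$ on $X$, since $\pi$ is finite and $\F_l$ is a direct summand of $\pi_*\F_l$. So $\omega$ pairs to zero with every class in $H_3(X)$ supported on a surface.

Choose $\lambda\in H_1(E_2)$ with $\eta(\lambda)=1$, and let $\gamma$ be as in (c). Then
$$\big\langle\omega,\ \pi_*b^*(\gamma\times[w_0]\times\lambda)\big\rangle=\pm\deg\gamma\neq0\quad\text{in }\F_l.$$
Hence $\pi_*b^*(\gamma\times[w_0]\times\lambda)$ is not supported on a surface.
\cqfd

\begin{rema}{\rm The proofs of Theorems \ref{theomain} and \ref{theogriff} need a nontrivial valuation on the ground field, so they give nothing over $\overline{\F}_p$. This agrees with \cite{schoen}. Under the Tate conjecture, the group $Z^{2n-2}(\,\cdot\,)_l$ vanishes on every closed fiber of the family of Theorem \ref{theojump}. We have proved this vanishing only at the supersingular points.}
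\end{rema}

\end{document}
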